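\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ax}{\mathbf{e}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\title[A hard molecule violating the ergodic hypothesis]
{Can one hard convex molecule violate the ergodic hypothesis at all densities?}
\author{Claude}
\date{Autonomous unpublished manuscript}

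\begin{document}

\begin{abstract}
  We construct a homogeneous convex body in $\R^3$, as close to the unit ball
  as desired in the $C^\infty$ topology, with the following property. For every
  $N\geq2$, and in every cubic torus of side greater than $4$ that has room for
  $N$ unit balls, the gas of $N$ elastically colliding copies of the body is
  not ergodic. It has an elliptic periodic orbit surrounded by invariant tori of
  positive measure. Thus the Boltzmann--Sinai ergodic hypothesis does not extend
  from balls to convex molecules, even if the shape is kept fixed while the
  number of molecules tends to infinity at a given density.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sect_intro}

In 1963 Sinai \cite{Sinai63} turned Boltzmann's ergodic hypothesis into a precise
conjecture: a gas of $N\geq 2$ hard balls on a flat torus is ergodic once its
trivial integrals are fixed. The case of two balls was settled in
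\cite{Sinai70,SinaiChernov}. After a long series of intermediate results,
Sim\'anyi proved hyperbolicity \cite{Simanyi02} and ergodicity \cite{Simanyi13}
for all $N$. The whole theory rests on the fact that hard balls form a
semi-dispersing billiard.

Ergodicity can be lost if the law of interaction is changed. Turaev and
Rom-Kedar \cite{TuraevRomKedar} found elliptic islands in smooth approximations
of dispersing billiards, and Donnay \cite{Donnay} found them for two soft
particles. Rom-Kedar and Turaev \cite{RomKedarTuraev} obtained stable motions of
any number of softly repelling particles in a container. Wojtkowski
\cite{Wojtkowski} found linearly stable orbits of two discs with no-slip
collisions.

Much less is known if the collisions remain hard and frictionless, and only the
shape of the molecules is changed. Convex bodies still scatter each other, but
they now also exchange energy of rotation. The closest earlier work known to us
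is that of Cowan \cite{Cowan1,Cowan2}. He represented planar systems of rotating
rigid particles as billiards, which need not be semi-dispersing, and studied the
consequences for their dynamics. This leads to the following question. Does the
Boltzmann--Sinai hypothesis hold for convex molecules in space, at least if they
are almost round and very numerous? In statistical mechanics the molecule is given
first, and $N$ then tends to infinity at a fixed density. A counterexample whose
shape depends on $N$, or whose density tends to zero, would leave this form of the
question open.

We show that the answer is negative. One body, arbitrarily close to a ball, gives
a non-ergodic gas for all $N$ and all densities at which the balls fit. We are
not aware of an earlier result of this kind for any single hard shape.

The mechanism is fast rotation. Suppose that a ball has a dent of depth
$\varepsilon$ and spins with angular velocity $\varepsilon^{-1/2}$. The dent then
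hardly deflects a trajectory, but it changes the linearized dynamics by a quantity
of order one. We show that such changes can stabilize a suitable hyperbolic
periodic orbit of hard balls.

Several earlier ideas enter the proof. Bunimovich and Grigo \cite{BunimovichGrigo}
obtained stable orbits in smoothed stadia of every length by prescribing the
curvature and its derivatives at the points of reflection, and by placing several
such modifications on one curve. We use both devices on the surface of the
molecule. Neutral spaces, sufficiency and the transversality of successive
singularities come from \cite{SinaiChernov,KSS}. Our closing lemma is a version of
Katok's \cite{Katok}. We prove it by convexity, in the spirit of \cite{BFK}.

The paper is organized as follows. Section~\ref{sect_results} describes the model
and states the results. In Section~\ref{sect_balls} we find, at any density, a
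periodic orbit of hard balls whose monodromy can be controlled. In
Section~\ref{sect_spin} we turn it into a stable orbit of spinning molecules, for
one value of $N$ and a short interval of densities. Section~\ref{sect_proofs}
combines countably many of these constructions on one body, and
Section~\ref{sect_conclusions} discusses the outcome. Two technical lemmas are
proved in the appendices.

\section{The Model and the Main Results}
\label{sect_results}

Let $K\subset\R^3$ be a convex body with $C^\infty$ boundary of positive curvature.
We describe $K$ by its support function $h$ on the sphere $S^2$, and we measure
closeness of bodies by closeness of their support functions. Unless stated
otherwise, $K$ is homogeneous and has mass one.

The \emph{$K$-gas} consists of $N$ copies of $K$ in the torus $\R^3/L\Z^3$. Between
collisions they move as free rigid bodies. At a collision two bodies receive
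opposite impulses along the common normal at their point of contact, and kinetic
energy is conserved. This is specular reflection with respect to the metric given
by the kinetic energy. We set the total momentum to zero, factor out common
translations, and fix a positive value of the energy. All such values are
equivalent under a rescaling of time. Ergodicity refers to the Liouville measure on
the resulting space.

We call $(N,L)$ \emph{admissible} if $N\geq2$, $L>4$, and the torus contains $N$
disjoint closed unit balls.

Consider a periodic orbit with a smooth Poincar\'e map on its energy level. We
call it \emph{KAM-stable} if the following conditions hold:
\begin{enumerate}[(a)]
  \item its multipliers $\lambda_1^{\pm1},\dots,\lambda_n^{\pm1}$ lie on the unit
    circle;
  \item $\prod\lambda_a^{j_a}\neq1$ for all integers $j_a$ with
    $0<\sum|j_a|\leq4$;
  \item the matrix of first Birkhoff coefficients is invertible.
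\end{enumerate}
By the KAM theorem, every neighborhood of such an orbit contains a union of
invariant tori which has positive measure in the energy level; see
\cite[Appendix~8]{Arnold} and \cite{Poschel}. In particular the flow is not
ergodic.

\begin{theorem}[All Particle Numbers and All Densities]
  \label{thm_main}
  Every $C^\infty$ neighborhood of the unit ball contains a homogeneous convex
  body $K$ such that, for every admissible pair $(N,L)$, the $K$-gas has a
  KAM-stable periodic orbit. None of these gases is ergodic.
\end{theorem}

The body $K$ is contained in the unit ball. The close packing of unit balls has
$1/(4\sqrt2)$ balls per unit volume, and so we obtain the following.

\begin{corollary}[Thermodynamic Limit]
  \label{cor_thermo}
  Let $K$ be as in Theorem~\ref{thm_main} and let $0<\mathsf d<1/(4\sqrt2)$. For
  all sufficiently large $N$ the $K$-gas with $N/L^3=\mathsf d$ is not ergodic.
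\end{corollary}

The stable orbits do not come from a symmetry or an additional conservation law,
and they survive perturbations of the shape.

\begin{corollary}[Open Sets of Shapes]
  \label{cor_open}
  For every compact set of admissible pairs, every $C^\infty$ neighborhood of the
  ball contains a nonempty open set of bodies whose gases are non-ergodic for all
  these pairs. This open set contains real-analytic bodies.
\end{corollary}

\section{Periodic Orbits of Hard Balls}
\label{sect_balls}

In this section $(N,L)$ is admissible and the molecules are unit balls, whose
rotation we ignore. A rotating dent will produce a small additional impulse that
depends on the moment of the collision. We therefore look for a periodic orbit on
which every perturbation is visible in the collision times.

\subsection{Notation and standard facts}

Let $E=\{q\in(\R^3)^N:\sum q_i=0\}$. A pair $i<j$ and a vector $k\in\Z^3$
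define a solid cylinder $A=\{q\in E:|y_A(q)|\leq2\}$, where
\begin{equation*}
  P_Aq=q_i-q_j,\qquad y_A(q)=P_Aq-Lk,\qquad
  n_A=\frac{y_A}{|y_A|},\qquad \nu_A=\frac{P_A^*n_A}{\sqrt2}.
\end{equation*}
Here $\nu_A$ is the outer unit normal of $A$. The gas is the billiard outside the
cylinders, taken modulo the projection $\Lambda$ of $(L\Z^3)^N$ to $E$. Since
$L>4$, two cylinders that meet belong to different pairs. We allow all speeds.

A trajectory segment is \emph{regular} if it has finitely many contacts with the
cylinders, all of them transversal and none at its ends, and if no ball takes part
in two contacts at once. Near such a segment the flow is analytic and symplectic.
Almost every trajectory is regular for all time, has distinct collision times, and
is recurrent in both directions. The \emph{graph} of a segment has the balls as
vertices and the collisions as edges. The data of the $c$-th collision are written
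$t_c,A_c,P_c,n_c,\nu_c$. The velocity changes there by $J_c\nu_c$, with $J_c>0$.

Let $V$ be the symplectic space of Jacobi fields $(\delta q,\delta v)$ along a
regular trajectory. We write $X_f=(\partial_vf,-\partial_qf)$ for Hamiltonian
vector fields and put
\begin{equation*}
  \theta_c=dt_c=-\frac{\nu_c\cdot\delta q}{\nu_c\cdot v}\in V^*,\qquad
  \cQ=\delta q\cdot\delta v .
\end{equation*}
The formula for $\theta_c$ holds on either side of the collision. At a collision
$\delta q$ is reflected, while $\delta q+\theta_cv$ and $v\cdot\delta v$ do not
change. Differentiating the law of reflection gives
\begin{equation}
  \label{eqn_Q}
  \dot\cQ=|\delta v|^2\ \text{ in flight},\qquad
  \cQ^+-\cQ^-=\frac{J_c}{2\sqrt2}\,|P_c(\delta q+\theta_cv)|^2 .
\end{equation}
Hence a nonzero Jacobi field cannot have $\delta q=0$ at two different times. If a
linear form on $V$ involves only $\delta q(t)$, then its Hamiltonian vector has
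$\delta q(t)=0$. Therefore:
\begin{equation}
  \label{eqn_noconj}
  \parbox{0.8\textwidth}{for $t\neq t'$, a nonzero linear form in $\delta q(t)$
  is never proportional to a nonzero linear form in $\delta q(t')$.}
\end{equation}

A Jacobi field is \emph{neutral} if $\cQ$ is constant along it. This means that
$\delta v=0$ and $P_c\delta q=\alpha_cP_cv$ at every collision. The number
$\alpha_c=-\theta_c$ is called the advance. The field $\mathsf v=(v,0)$ is
neutral, and all its advances equal $1$. A regular segment is \emph{sufficient} if
its graph is connected and all its neutral fields are multiples of $\mathsf v$.
This is an open condition.

\begin{lemma}[Existence of a sufficient segment]
  \label{lem_sufficient}
  For every admissible pair $(N,L)$ there is a sufficient segment.
\end{lemma}

If the interior of the configuration space is connected, this is contained in
\cite{Simanyi02}. We cannot assume connectedness at all densities, so we give a
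proof in Appendix~\ref{app_sufficient}.

\subsection{Construction of the periodic orbit}

\begin{lemma}[Collision times as coordinates]
  \label{lem_times}
  There is a sufficient segment along which the forms $\theta_c$ span $V^*$ and
  every ball has two collisions with non-parallel normals $n_c$.
\end{lemma}
\begin{proof}
  Let $U$ be an open set of phase points whose segments on $[0,T_0]$ are
  sufficient. Among all points of $U$ and all regular prolongations of their
  segments, choose one for which the forms $dt_c$ have the largest rank. The rank
  is then constant near that point. Suppose that it is less than $\dim V$.

  Take a nearby point $x$ whose trajectory is regular, has distinct collision
  times and is recurrent. We also require the following for each of its free
  flights $q+tv$: the polynomials $|y_A(q+tv)|^2-4$ in $t$ have degree two, have
  simple roots, and have no common roots for different $A$. This holds for almost
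  every $x$. Let $x(s)$, $0\leq s\leq1$, be an embedded analytic arc from $x$
  inside a common level set of the chosen collision times. By maximality of the
  rank, the time of any other collision is also locally constant in $s$, wherever
  the trajectory is regular up to that collision.

  We claim that, for each $c$ and all but finitely many $s$, the trajectory of
  $x(s)$ has the same cylinders and collision times as that of $x$ up to the
  $c$-th collision, and that the outgoing line extends analytically to all
  $s\in[0,1]$. Assume this for $c$. The outgoing line meets $\partial A_{c+1}$ at
  time $t_{c+1}$ for small $s$, hence for all $s$. Only finitely many cylinders can
  be reached by that time. Their discriminants and resultants do not vanish at
  $s=0$, so they vanish for finitely many $s$ only. For any other $s$ the next
  contact is a transversal collision with one cylinder $A$, at a locally constant
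  time $t\leq t_{c+1}$. By analyticity the line with $s=0$ meets $\partial A$ at
  time $t$ as well. Thus $A=A_{c+1}$ and $t=t_{c+1}$. The formula for the
  reflection at time $t_{c+1}$ is analytic in $s$, and the claim follows. The same
  argument applies to the past.

  We obtain two distinct trajectories $q(t),q'(t)$ in $E$ with the same cylinders
  and collision times for all $t\in\R$. Put $\eta=q'-q$. In flight the derivative
  of $\eta\cdot\dot\eta$ is $|\dot\eta|^2$. At a collision it jumps by
  $(J_c+J_c')|P_c\eta|^2/(4\sqrt2)$. So $|\eta|^2$ is a convex function of $t$.
  Moreover $\dot\eta$ is bounded and $|P_c\eta(t_c)|\leq4$. Each visit to $U$ is
  followed within time $T_0$ by collisions with a connected graph. Hence $\eta$ is
  bounded at the times of these visits, which tend to $\pm\infty$, and $|\eta|^2$
  is constant. Then $\dot\eta=0$ and $P_c\eta=0$ for all $c$, so $\eta=0$. This
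  contradiction shows that the rank is full.

  Now prolong a typical nearby segment until every ball has had two collisions at
  different times. Suppose that their normals were parallel on an open set. Then a
  component of the first normal would equal, up to sign, a component of the
  second, contrary to \eqref{eqn_noconj}. So a small perturbation makes all these
  pairs non-parallel.
\end{proof}

\begin{lemma}[Closing lemma]
  \label{lem_closing}
  Let $x_0$ lie between two collisions of a sufficient segment with distinct
  collision times. Then every neighborhood of $x_0$ meets a regular periodic orbit
  with distinct collision times.
\end{lemma}
\begin{proof}
  We work at unit speed. Let $U$ be a small neighborhood of $x_0$. Each visit to
  $U$ determines a segment close to the given one, which we call a
  \emph{window}.

  \emph{Step 1: an almost closed trajectory.}
  Let $d_A$ be the distance from $q$ to $A$. Let $r(q,v)$ be the least of the
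  numbers $1$, $d_A+d_B$ with $A\neq B$, and $d_A+|\nu_A\cdot v|$. The set
  $\{r<\delta\}$ has measure $O(\delta^2)$. A trajectory that enters it stays in
  $\{r<C\delta\}$ for a time $\delta$. So the points that enter it within unit
  time have measure $O(\delta)$. By the Borel--Cantelli lemma, almost every $x$
  satisfies $r(x_t)\geq\epsilon(1+|t|)^{-2}$ for some $\epsilon>0$. By the ergodic
  theorem, for almost every $x\in U$ and small $\epsilon$, each of the intervals
  $[0,t]$ and $[-t,0]$ contains at least $\epsilon t-1/\epsilon$ disjoint windows.

  Fix $\epsilon$ so that the points of $U$ with both properties form a set of
  positive measure. By recurrence there are $x$ and $x_T$ in this set with $T$
  arbitrarily large and $d=\dist(x,x_T)$ arbitrarily small. Below, $C$ and
  $\epsilon$ denote positive constants independent of $T$ and $d$. Put
  $\langle t\rangle=1+\min(t,T-t)$. Then
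  \begin{equation}
    \label{eqn_tempered}
    r(x_t)\geq\epsilon\langle t\rangle^{-2}\qquad(0\leq t\leq T).
  \end{equation}
  Take a maximal family of disjoint windows that contains those at $0$ and $T$.
  Every $t$ has at least $\epsilon\langle t\rangle-C$ of them on either side.
  It follows that, between two consecutive windows, $\langle t\rangle$ varies by a
  bounded factor and the elapsed time is at most $C\langle t\rangle$.

  Let $q_1,\dots,q_m\in E$ be the collision points in $(0,T)$. Choose
  $l\in\Lambda$ with $q(T)-q(0)-l=O(d)$, and put $q_{c+m}=q_c+l$ and
  $A_{c+m}=A_c+l$. Write $q_{c+1}-q_c=\tau_cv_c$ with $|v_c|=1$. Then
  \begin{equation*}
    v_c-v_{c-1}=J_c\nu_c+u_c,
  \end{equation*}
  where $u_1,u_m=O(d)$ and the other $u_c$ vanish. By \eqref{eqn_tempered} we have
  $\tau_c,J_c\geq\epsilon\langle t_c\rangle^{-2}$. The windows at $0$ and $T$ merge
  into one window of this periodic polygon.

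  \emph{Step 2: the shortest polygon.}
  Minimize $\sum_{c=1}^m|q'_{c+1}-q'_c|$ over all $q'_c\in A_c$ with
  $q'_{c+m}=q'_c+l$. This convex problem has a solution, since the graph is
  connected. At a solution, with $\tau_c'=|q'_{c+1}-q'_c|$, there are vectors
  $v'_c$ such that
  \begin{equation*}
    |v'_c|\leq1,\qquad q'_{c+1}-q'_c=\tau'_cv'_c,\qquad
    v'_c-v'_{c-1}=J'_c\nu'_c .
  \end{equation*}
  Here $J'_c\geq0$, and $J'_c=0$ unless $q'_c\in\partial A_c$. Put
  $\eta_c=q'_c-q_c$, $w_c=v'_c-v_c$ and
  \begin{equation*}
    e_c=(\eta_{c+1}-\eta_c)\cdot w_c+\eta_c\cdot(J'_c\nu'_c-J_c\nu_c).
  \end{equation*}
  The first term equals $(\tau_c+\tau'_c)(1-v_c\cdot v'_c)$. Since both $q_c$ and
  $q'_c$ belong to $A_c$, we get
  \begin{gather}
    \label{eqn_gain}
    e_c\geq\tfrac12(\tau_c+\tau'_c)|w_c|^2+\tfrac{1}{4\sqrt2}J_c|P_c\eta_c|^2,\\
    \label{eqn_telescope}
    \eta_{c+1}\cdot w_c-\eta_c\cdot w_{c-1}=e_c-\eta_c\cdot u_c .
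  \end{gather}

  \emph{Step 3: exponential closeness.}
  Suppose that $P_c\eta_c=0$ and $\eta_{c+1}-\eta_c\in\R v_c$ throughout the
  segment of $x_0$. Then the $\eta_c$ are the displacements of the collision points
  under a neutral field, so they vanish. This injectivity is uniform over all
  windows. The component of $\eta_{c+1}-\eta_c$ orthogonal to $v_c$ is at most
  $\tau'_c|w_c|\leq(2\tau'_ce_c)^{1/2}$. Let $e$ be the sum of the $e_c$ and $H$
  the maximum of the $|\eta_c|$ over a window. Inside the window
  $\tau'_c\leq C+2H$. Hence $H^2\leq Ce(1+H)$, that is, $H\leq C(\sqrt e+e)$.

  Summing \eqref{eqn_telescope} over a period now gives $\sum e_c=O(d^2)$. So in
  every window $H\leq C\sqrt e$, and $|\eta_{c+1}\cdot w_c|\leq Ce$ on its inner
  links. Let $\Sigma_j$ be the sum of the $e_c$ from the $j$-th window on the left
  to the $j$-th window on the right, both included. By \eqref{eqn_telescope} we
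  have $\Sigma_{j+1}\leq C(\Sigma_j-\Sigma_{j+1})$. Thus $\Sigma_j$ decays
  geometrically, and $e_c\leq Cd^2\exp(-\epsilon\langle t_c\rangle)$.

  By minimality, between two consecutive windows the new polygon is longer than
  the old one by at most $O(d)$. Hence $\tau'_c\leq C\langle t_c\rangle$. By
  \eqref{eqn_gain}, each of $|w_c|$, $\tau'_c|w_c|$ and $|P_c\eta_c|$ is at most
  $Cd\exp(-\epsilon\langle t_c\rangle)$. Between the windows the numbers
  $b_c=\dist(\eta_c,\R v_c)$ satisfy
  \begin{equation*}
    b_{c+1}\leq b_c+\tau'_c|w_c|+2|\nu_{c+1}\cdot\eta_{c+1}|,\qquad
    |\eta_c|\leq C(b_c+|P_c\eta_c|)/J_c .
  \end{equation*}
  Sum the first inequality, starting from the preceding window. The number of
  terms is polynomial in $\langle t_c\rangle$, so
  $|\eta_c|\leq Cd\exp(-\epsilon\langle t_c\rangle)$.

  \emph{Step 4: conclusion.}
  For small $d$ these errors are much smaller than the right-hand side of
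  \eqref{eqn_tempered}. Hence $\tau'_c>0$ and $J'_c>0$, so the new polygon is
  reflected specularly and transversally at every vertex. The distance from an old
  link to any cylinder other than the two that it joins is at least the minimum of
  $r$ on that link. Therefore the new links avoid these cylinders too. The new
  polygon is a regular periodic orbit that passes within $O(d)$ of $x$.
\end{proof}

\begin{proposition}[The reference orbit]
  \label{prop_orbit}
  There is a regular periodic orbit, with distinct collision times and a connected
  graph, that has the following properties.
  \begin{enumerate}[(i)]
    \item The forms $\theta_c$, $c\in\Z$, span $V^*$.
    \item Every ball has two collisions with non-parallel normals.
    \item Every vector fixed by a positive power of the monodromy $M_0\in\Sp(V)$ is
      a multiple of $\mathsf v$.
    \item The orbit continues smoothly to all nearby values of $L$.
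  \end{enumerate}
\end{proposition}
\begin{proof}
  The conclusions of Lemma~\ref{lem_times} are open conditions. By
  Lemma~\ref{lem_closing} they hold for a segment of a periodic orbit. A periodic
  Jacobi field is neutral by \eqref{eqn_Q}, which gives (iii). If $v\cdot\delta v=0$
  and the field is periodic modulo $\mathsf v$, then $\cQ$ is still periodic, and
  the field is again neutral. So $1$ is not a multiplier of the Poincar\'e map,
  and (iv) follows from the implicit function theorem.
\end{proof}

\subsection{Control of the monodromy matrix}

For $\theta\in V^*$ consider the symplectic shears
$T_\theta(\kappa)z=z+\kappa\,\theta(z)X_\theta$. Let the reference orbit have $m_0$
collisions per period, so that $\theta_{c+m_0}=\theta_c\circ M_0$. A \emph{word} is
a sequence $\kappa=(\kappa_1,\dots,\kappa_m)$ of real numbers with $m=km_0$ and
$k\geq1$. Its \emph{value} is
\begin{equation*}
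  M(\kappa)=M_0^k\,T_{\theta_m}(\kappa_m)\cdots T_{\theta_1}(\kappa_1).
\end{equation*}
Concatenating words multiplies their values, so the values form a semigroup.

\begin{lemma}[Semigroups containing shears]
  \label{lem_semigroup}
  Let $\cS\subset\Sp(V)$ be a semigroup with nonempty interior. If $\cS$ contains
  a coset $g_0T_\theta(\R)$ with $\theta\neq0$, then $\cS=\Sp(V)$.
\end{lemma}
\begin{proof}
  The interior $\cS^\circ$ is a two-sided ideal of $\cS$. We first show that it is
  transitive on $V\setminus\{0\}$. Let $\dim V=2n$. By alternating the coset with
  suitable elements of $\cS^\circ$ we find a family
  $g\,T_{\vartheta_{2n}}(\kappa_{2n})\cdots T_{\vartheta_1}(\kappa_1)$ in $\cS$
  for which the $\vartheta_j$ are a basis of $V^*$. Given $x$ and $y$, write
  $g^{-1}y-x=\sum s_jX_{\vartheta_j}$. The choice
  \begin{equation*}
    \kappa_j=s_j\Big/\vartheta_j\Big(x+\sum_{l<j}s_lX_{\vartheta_l}\Big)
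  \end{equation*}
  sends $x$ to $y$. The denominators are nonzero linear functions of $(x,y)$, so
  this works for a dense set of pairs. For arbitrary $x,y\neq0$ the sets
  $\cS^\circ x$ and $(\cS^\circ)^{-1}y$ are open, and transitivity follows.

  Fix $x\neq0$, and let $x^\omega$ be its symplectic complement. The elements of
  $\cS^\circ$ that fix $x$ induce a nonempty open semigroup $\cS'$ in
  $\Sp(x^\omega/\R x)$. We claim that $\cS'$ is the whole group. For $n=1$ this is
  trivial. For $n>1$ choose $z\in\ker\theta\setminus\R X_\theta$, and
  $g,g'\in\cS^\circ$ with $gx=z$ and $g'g_0z=x$. The elements
  $g'g_0T_\theta(\kappa)g$ fix $x$ and induce a coset of nontrivial shears on
  $x^\omega/\R x$. So the claim follows by induction on $n$.

  Thus some element of $\cS^\circ$ acts trivially on $x$ and on $x^\omega/\R x$.
  It is unipotent, say equal to $\exp e$. We finish by a standard argument of
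  control theory, cf.\ \cite{SanMartin}. If $e\neq0$, the Jacobson--Morozov theorem
  gives an $\mathfrak{sl}_2$-triple $(e,h,f)$. The element $\exp(e-t^2f)$ has finite
  order when $t\neq0$ is a rational multiple of $\pi$, and it lies in $\cS^\circ$
  when $t$ is small. Hence $\cS^\circ$ contains the identity. Since $\Sp(V)$ is
  connected, $\cS=\Sp(V)$.
\end{proof}

\begin{proposition}[Control of the monodromy]
  \label{prop_control}
  The map $\kappa\mapsto M(\kappa)$ is a submersion at some word. Every element of
  $\Sp(V)$ is the value of a word.
\end{proposition}
\begin{proof}
  Join $c,c'\in\Z$ if the Poisson bracket $\{\theta_c,\theta_{c'}\}$ is nonzero.
  By Proposition~\ref{prop_orbit}(i), the components of this graph split $V$ into
  finitely many symplectically orthogonal summands, which $M_0$ permutes. Since
  $\theta_c(\mathsf v)=-1$ for all $c$, the vector $\mathsf v$ has a nonzero part in
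  every summand. A power of $M_0$ fixes all these parts. By
  Proposition~\ref{prop_orbit}(iii) the graph is therefore connected.

  It follows that the squares $\theta_c^2$ generate the Lie algebra of all
  quadratic forms. Indeed, suppose that we have obtained all products of elements
  of a subspace $W\subset V^*$, and that $\theta_c$ does not commute with $W$. The
  identity $\{u^2,\theta_c^2\}=4\{u,\theta_c\}\,u\theta_c$ gives $u\theta_c$ for
  generic $u\in W$, hence for all $u\in W$. So $W$ can be enlarged by $\theta_c$.

  Let $\mathcal W$ be the set of values of words with $k=1$. The Zariski closures
  of the sets $\mathcal W^kM_0^{-k}$ are irreducible and increase with $k$. So for
  large $k$ they all equal one variety $Y$. For $w\in\mathcal W$ we have
  $wY\subset YM_0$, and equality holds by dimension. Hence the closed group
  $\{g:gY=Y\}$ contains $M_0^{-1}\mathcal W$ and is normalized by $M_0$. It then
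  contains all $T_{\theta_c}(\R)$, so it is $\Sp(V)$. Thus $Y=\Sp(V)$, and the
  polynomial map $M$ is a submersion at a generic long word. Now
  Lemma~\ref{lem_semigroup} applies.
\end{proof}

\section{Elliptic Periodic Orbits for Fast Rotation}
\label{sect_spin}

In this section we fix an admissible pair $(N,L_0)$ and consider bodies with
support function $1+\varepsilon\gamma$, where $\gamma\in C^\infty(S^2)$. For the
moment we do not assume that they are homogeneous. Instead we prescribe that the
center of mass is the origin, and that the tensor of inertia is a scalar
$I\in[\frac13,\frac12]$. Homogeneity is restored in Section~\ref{sect_proofs}.

We first compute the limit of the return map as the spin tends to infinity. Then we
prescribe the jets of $\gamma$ at the points of contact. The linear terms create a
periodic orbit, the quadratic terms make it elliptic, and the quartic terms give
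the twist.

\subsection{The limit of the return map}

We run through the reference orbit $k\geq3$ times, where $k$ will be fixed in
Proposition~\ref{prop_linear}. We choose the speed so that this takes time $2\pi$.
The collision times are $0<t_1<\dots<t_m<2\pi$. We put $\chi_c=J_c/\sqrt2$, so
that the velocity jumps by $\chi_cP_c^*n_c$. A \emph{contact} is a pair
$\sigma=(c,i)$, where $i$ is one of the two balls in collision $c$. Let
$n_\sigma=\pm n_c$ be the outer normal of ball $i$ at this contact. All these data
depend smoothly on $L$ near $L_0$.

Choose a unit vector $\ax$ which is parallel to no $n_c$, and such that every ball
has two normals with non-parallel projections to $\ax^\perp$. All bodies will spin
about axes close to $\ax$, with angular velocity close to a large integer
$\Omega$. Put $\mu=1/\Omega$ and $G_*=I\Omega$.

We use a regularized form of the Andoyer variables. Let a body have attitude
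$R\in\SO(3)$ and angular momentum $G\ell$, where $|\ell|=1$. Put
$\ell'=R^{-1}\ell$. For $\ell$ near $\ax$ let $\mathsf A(\ell)$ be a smooth family of
rotations with $\mathsf A(\ell)\ax=\ell$ and $\mathsf A(\ax)=1$. Then
\begin{equation*}
  R=\mathsf A(\ell)\,\mathsf Z(\varphi)\,\mathsf A(\ell')^{-1},
\end{equation*}
where $\mathsf Z(\varphi)$ is the rotation by $\varphi$ about $\ax$. The canonical
one-form is $G(d\varphi+\alpha(\ell)-\alpha(\ell'))$ with
$\alpha=\ax\cdot(\mathsf A^{-1}d\mathsf A)$. Since $d\alpha$ is an area form, we can
choose $\mathsf A$ and coordinates $x,y$ centered at $\ax$ so that
$\alpha=\frac12(x\,dy-y\,dx)$. In terms of
\begin{equation*}
  a=\sqrt{G/G_*}\,\big(x(\ell),y(\ell),x(\ell'),y(\ell')\big)\in\R^4
\end{equation*}
the symplectic form is $dG\wedge d\varphi+G_*(da^1\wedge da^2-da^3\wedge da^4)$. In
free motion $G$ and $a$ are constant and $\dot\varphi=G/I$. We write
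$R(\varphi,a)$ for the attitude when $G=G_*$.

Let $\mu z$, with $z\in V$, be the deviation of $(q,v)$ from the initial point of
the reference orbit. Put $G_i=G_*+\mu\sqrt I\,p_i$. Consider the energy level that
contains the points with $z=0$ and $p=0$, and in it the section $\varphi_1=0$. On
this section we have coordinates
\begin{equation*}
  \zeta=\big(z;\ (\varphi_i,p_i)_{i\geq2};\ (a_i)_{i\geq1}\big)
  \in E_1\oplus E_2\oplus E_3 .
\end{equation*}
After division by $\mu^2$, the symplectic form becomes
\begin{equation*}
  \omega_\rho=\sum_{l=1}^3\rho_l^{-1}\omega_l,\qquad
  \rho_1=1,\quad\rho_2=\mu/\sqrt I,\quad\rho_3=\mu^3/I,
\end{equation*}
with fixed constant forms $\omega_l$ on $E_l$. We also write $\rho$ for the operator
that multiplies $E_l$ by $\rho_l$. Let $F$ be the return map to the section after
$\Omega$ turns of $\varphi_1$. It preserves $\omega_\rho$.

Define the functions
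\begin{equation*}
  V_c=\chi_c\sum_{\sigma=(c,i)}
  \gamma\big(R(\varphi_i+\theta_c(z),a_i)^{-1}n_\sigma\big),\qquad\varphi_1=0 .
\end{equation*}
Put $z_0=z$ and $z_c=z_{c-1}+(\partial V_c/\partial\theta_c)\,X_{\theta_c}$. Here and
below the derivatives of $V_c$ are evaluated at $(z_{c-1},\varphi,a)$. Let $\cF$ be
the map with components
\begin{equation}
  \label{eqn_limit}
  \begin{aligned}
    \cF_z&=M_0^kz_m-z, &
    \cF_{\varphi_i}&=2\pi\Big(p_i+\sum_{j\geq2}p_j\Big),\\
    \cF_{p_i}&=-\sum_c\partial_{\varphi_i}V_c,\qquad &
    \cF_a&=\sum_cX^a_{V_c},
  \end{aligned}
\end{equation}
where $X^a$ is the Hamiltonian vector field in $a$ with respect to $\omega_3$. Note
that $\cF$ does not depend on $I$.

\begin{lemma}[Limit of fast rotation]
  \label{lem_limit}
  Suppose that $\Omega\to\infty$, that $\varepsilon\Omega^2\to1$, and that
  $\Omega t_c\to0$ modulo $2\pi$ for all $c$. Then
  $\rho^{-1}(F-\id)-\cF\to0$ in $C^3$ on compact sets, uniformly in $I$ and in $L$
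  near $L_0$. In the frames of the bodies, the outer normals at the points of
  contact tend to the arguments of $\gamma$ in the functions $V_c$.
\end{lemma}
\begin{proof}
  Let $y=y_{A_c}(q)$. The signed distance between the two bodies is
  \begin{equation*}
    D=\max_{n\in S^2}\big[n\cdot y-h(-R_i^{-1}n)-h(R_j^{-1}n)\big]
    =|y|-2-\varepsilon U+O(\varepsilon^2),
  \end{equation*}
  where $U=\gamma(-R_i^{-1}n)+\gamma(R_j^{-1}n)$ is evaluated at $n=y/|y|$. This
  expansion holds with all derivatives. Contact is possible only when
  $|y|-2=O(\mu^2)$. There $\dot D=-\chi_c+O(\mu)$ before the collision, and
  $\dot D=\chi_c+O(\mu)$ after it. So each reference collision gives exactly one
  collision, and there are no others. It occurs at time
  $t_c+\mu\theta_c+O(\mu^2)$. At that time the angle of body $i$ is
  $\varphi_i+\Omega t_c+\theta_c+O(\mu)$.

  Treat $\varepsilon\Omega^2$ and the angles $\Omega t_c$ as independent
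  parameters, and measure time near $t_c$ in units of $\mu$. By the implicit
  function theorem applied to $D/\mu$, all rescaled quantities are smooth in
  $\zeta$, in these parameters, in $I$ and $L$, and in $\mu$ up to $\mu=0$. Hence it
  suffices to compute leading terms for $\varepsilon=\mu^2$ and $\Omega t_c=0$.

  At the collision the momenta jump by $\chi\,dD$. Conservation of energy gives
  $\chi=-2\dot D/\|dD\|^2$, and $\|dD\|^2=2+O(\mu^4)$. Both bodies turn at the rate
  $1/\mu$, so
  \begin{equation*}
    \chi=-n\cdot P_cv+\frac{\mu}{\chi_c}\,\frac{\partial V_c}{\partial\theta_c}
    +O(\mu^2).
  \end{equation*}
  The first term is the impulse for balls. Just after the collision we have
  $X_{\theta_c}=(0,P_c^*n_c/\chi_c)$. So the second term changes the Jacobi field
  $z_{c-1}$ into $z_c$, up to $O(\mu)$. To leading order the angular momenta jump
  by $-\mu^2\chi_c\,d_RU$, and the attitudes do not change. In our coordinates this
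  reads
  \begin{equation*}
    \Delta p_i=\rho_2\big(-\partial_{\varphi_i}V_c+O(\mu)\big),\qquad
    \Delta a=\rho_3\big(X^a_{V_c}+O(\mu)\big),\qquad
    \Delta\varphi_i=O(\mu^3).
  \end{equation*}

  The equation of the energy level gives $\sum_{i\geq1}p_i=O(\mu)$. The return
  time is $2\pi+O(\mu^2)$, and the correction affects $z$ by $O(\mu)$. During this
  time $\varphi_i-\varphi_1$ increases by $2\pi\rho_2(p_i-p_1)+O(\mu^2)$. This gives
  \eqref{eqn_limit}.
\end{proof}

\subsection{Construction of the periodic orbit}

A \emph{double lune} with axis $\ax$ is the set of points of $S^2\setminus\{\pm\ax\}$
whose longitude, taken modulo $\pi$, belongs to a given open interval. We fix an
arbitrarily thin double lune $O$, and place all points of contact inside it. This
will leave room on the molecule for the other values of $N$ and $L$.

\begin{lemma}[Prescribed delays]
  \label{lem_delays}
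  For any numbers $\theta_1^*,\dots,\theta_m^*$ there are $z_0\in V$ and numbers
  $f_c$ such that the sequence $z_c=z_{c-1}+f_cX_{\theta_c}$ satisfies
  $M_0^kz_m=z_0$ and $\theta_c(z_{c-1})=\theta_c^*$ for all $c$.
\end{lemma}
\begin{proof}
  This linear system is square. A solution of the homogeneous system is a periodic
  Jacobi field with additional jumps of $\delta v$ along $\nu_c$. Since
  $\nu_c\cdot\delta q=0$, these jumps do not change $\cQ$. By \eqref{eqn_Q} we get
  $\delta v=0$ and $P_c\delta q=0$ for all $c$. So $\delta q$ is constant, and it
  vanishes because the graph is connected. Then all $f_c$ vanish as well.
\end{proof}

Choose the $\theta_c^*$ so that the points
$x_\sigma=\mathsf Z(-\theta_c^*)n_\sigma$ lie in $O$, and so that different
collisions give different longitudes modulo $\pi$. These $2m$ points are distinct.
Near $x_\sigma$ we use two coordinates that vanish at $x_\sigma$: the decrease
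$\Phi$ of the longitude, and the increase $\Psi$ of the height $\ax\cdot x$. We
require that near $x_\sigma$
\begin{equation}
  \label{eqn_jets}
  \chi_c\gamma=-1+f_\sigma\Phi+b_\sigma\Psi
  +\tfrac12\kappa_\sigma\Phi^2+\tfrac12\beta_\sigma\Psi^2
  +s_\sigma\Phi^4+s'_\sigma\Psi^4 .
\end{equation}
For any values of the coefficients there is such a function $\gamma\leq0$ with
support in $O$.

Let $\zeta^*=(z_0;0;0)$ with $z_0$ from Lemma~\ref{lem_delays}. Let $\Phi_\sigma$ and
$\Psi_\sigma$ be the coordinates of the argument of $\gamma$ in $V_c$. For $a=0$ we
have
\begin{equation*}
  \Phi_\sigma=\varphi_i+\theta_c-\theta_c^*,\qquad\Psi_\sigma=0 .
\end{equation*}
The height of $R^{-1}n_\sigma$ is $R\ax\cdot n_\sigma$. So at the reference values
the differential of $\Psi_\sigma$ is the following form in $a_i$:
\begin{equation*}
  \psi_\sigma=\delta\ell_i\cdot n_\sigma-\delta\ell'_i\cdot x_\sigma,\qquad
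  \delta\ell_i,\ \delta\ell_i'\in\ax^\perp .
\end{equation*}
Three repetitions of one contact have the same $n_\sigma$, and three different
points $x_\sigma$ on one circle. The differences of their forms span all forms in
$\delta\ell_i'$. By the choice of $\ax$ it follows that
\begin{equation}
  \label{eqn_psi}
  \text{the forms $\psi_\sigma$ span $E_3^*$.}
\end{equation}

Since the graph is connected, we can split each $f_c$ as $f_{(c,i)}+f_{(c,j)}$ so
that $\sum_cf_{(c,i)}=0$ for all $i\geq2$. To do this, work along a spanning tree
from its leaves towards ball $1$. Then the first three components in
\eqref{eqn_limit} vanish at $\zeta^*$. By \eqref{eqn_psi} we can choose the
$b_\sigma$ so that the last one vanishes too. Thus $\cF(\zeta^*)=0$ for $L=L_0$,
whatever the remaining coefficients are. We move the origin to $\zeta^*$.

\subsection{Linear stability analysis}

The map $F$ has three time scales, and we need a stability criterion that takes
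them into account. Let $\cF$ be any smooth germ with $\cF(0)=0$. Write
$\cA=D\cF(0)$ as a $3\times3$ block matrix. Put $S_1=\cA_{11}$ and
$S_2=\cA_{22}-\cA_{21}S_1^{-1}\cA_{12}$. Let $S_3$ be the Schur complement in $\cA$
of its upper left $2\times2$ block.

We call $\cA$ \emph{elliptic} if $1+S_1$ has eigenvalues $e^{\pm i\varpi}$, if $S_2$
and $S_3$ have eigenvalues $\pm i\varpi$, and if within each of the three groups
the real frequencies $\varpi$ satisfy no integer relation of order at most four. In
the first group relations are understood modulo $2\pi$. A \emph{mode of level $l$}
is a complex vector $e=(e_1,e_2,e_3)$ such that $e_l$ is an eigenvector of $S_l$,
$e_j=0$ for $j>l$, and $(\cA e)_j=0$ for $j<l$.

An \emph{approximating sequence} for $\cF$ is a sequence of
$\omega_\rho$-symplectic germs $F$ fixing $0$, with $\rho_1=1$, $\rho_2\to0$ and
$\rho_3/\rho_2\to0$, such that the $3$-jet of $\rho^{-1}(F-\id)$ tends to that of
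$\cF$.

\begin{lemma}[Three time scales]
  \label{lem_scales}
  Let $F$ be an approximating sequence for $\cF$.
  \begin{enumerate}[(i)]
    \item Let $l\in\{2,3\}$, and let $S_j$ be invertible for $j<l$. Then the
      nonzero spectrum of $S_l$ is symmetric about the imaginary axis.
    \item Let $\cA$ be elliptic. Then eventually $0$ is an elliptic fixed point of
      $F$ with no resonances up to order four. There are eigenvectors $e_a$ of
      $DF(0)$, one for each conjugate pair, which converge to modes that depend
      only on $\cA$. In the coordinates $\zeta=\sum(w_ae_a+\bar w_a\bar e_a)$
      Hamilton's equations read
      $\dot w_a=i\rho_{(a)}\,\partial H/\partial\bar w_a$, where $\rho_{(a)}=\rho_l$
      if $e_a$ has level $l$.
    \item In the situation of (ii), write the Birkhoff normal form as
      \begin{equation*}
        w_a\mapsto\lambda_aw_a\exp\Big(i\rho_{(a)}\sum_bB_{ab}|w_b|^2\Big)
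        +O(|w|^4).
      \end{equation*}
      The symmetric matrices $B$ are bounded. Any two of their limit points, along
      any approximating sequences for $\cF$, differ by at most a constant that
      depends only on the $2$-jet of $\cF$.
  \end{enumerate}
\end{lemma}

The proof is given in Appendix~\ref{app_scales}.

The map \eqref{eqn_limit} has an explicit approximating sequence. Let $\tilde V_c$ be
the function $V_c$, centered at its reference point and with its affine part
removed. Let $H_0=\pi\sum_{i\geq2}p_i^2+\pi(\sum_{i\geq2}p_i)^2$. Using time-one maps
with respect to $\omega_\rho$, and letting $M_0^k$ act on $z$ only, put
\begin{equation}
  \label{eqn_model}
  F^0=M_0^k\circ\exp X_{H_0}\circ\exp X_{\tilde V_m}\circ\dots\circ
  \exp X_{\tilde V_1}.
\end{equation}
In the limit the flow of $\tilde V_c$ preserves $\theta_c$, $\varphi$ and $a$.
Hence $\rho^{-1}(F^0-\id)$ tends to $\cF$ with all derivatives.

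\begin{proposition}[Ellipticity]
  \label{prop_linear}
  One can choose $k$, the $\kappa_\sigma$ and the $\beta_\sigma$ so that $\cA$ is
  elliptic.
\end{proposition}
\begin{proof}
  For $a=0$ the quadratic part of $\tilde V_c$ is
  $\frac12\sum_\sigma\kappa_\sigma(\theta_c+\varphi_i)^2$. So $S_1$ and $S_2$ depend
  only on $k$ and the $\kappa_\sigma$. For a collision $c$ of the balls $i,j$ write
  \begin{equation*}
    \kappa_{(c,i)}=\tfrac12\kappa_c+u_c,\qquad\kappa_{(c,j)}=\tfrac12\kappa_c-u_c .
  \end{equation*}
  Then $1+S_1=M(\kappa)$. Put
  $Y_c=\theta_c\circ T_{\theta_{c-1}}(\kappa_{c-1})\cdots T_{\theta_1}(\kappa_1)$.

  \emph{First level.}
  By Proposition~\ref{prop_control} there is a word with value $1$ at which $M$ is
  a submersion. Fix a spanning tree of the collision graph. For each of its edges,
  append a word with some value $g$, then one period of zeros, and then a word with
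  value $(M_0g)^{-1}$. In the period of zeros mark a collision that represents this
  edge. By varying $g$ we can make its form $Y_c$ equal to any nonzero form. We thus
  obtain a word with $k\geq3$ and value $1$, at which $M$ is a submersion, and for
  which the $N-1$ marked forms $Y_c$ are independent.

  Choose a Euclidean norm on $V$ such that the frequencies of the Hamiltonian
  $H=\frac12|z|^2$ are rationally independent. For small $\delta>0$, a change of the
  word by $O(\delta)$ gives $M(\kappa)=\exp(-\delta X_H)$. Then $S_1$ is as
  required.

  \emph{Second level.}
  Put $Y[\varphi]=\sum_{\sigma=(c,i)}\kappa_\sigma\varphi_iY_c$. For $a=0$ the first
  component of $\cA\zeta$ is $M(\kappa)(z+X_{Y[\varphi]})-z$. Identify $V^*$ with
  $V$ by the chosen norm. This component then vanishes for
  $z=\delta^{-1}Y[\varphi]+O(|\varphi|)$. Moreover
  \begin{equation*}
    (\cA\zeta)_{p_i}=-\sum_c\kappa_{(c,i)}Y_c(z)+O(|\varphi|)
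    =-\frac1{2\delta}\,\partial_{\varphi_i}|Y[\varphi]|^2+O(|\varphi|).
  \end{equation*}
  So as $\delta\to0$ the spectrum of $\sqrt\delta\,S_2$ tends to that of the
  oscillator $H_0+\frac12|Y[\varphi]|^2$.

  Let $u_c=0$ for the unmarked collisions, and let the marked $u_c$ be large. The
  differences $\varphi_i-\varphi_j$ along the tree are coordinates, and the marked
  $Y_c$ are independent. Hence $|Y[\varphi]|^2$ is comparable with
  $\sum u_c^2(\varphi_i-\varphi_j)^2$, with constants independent of the $u_c$. By
  the min--max principle, the ordered frequencies of the oscillator are comparable
  with the ordered marked numbers $u_c$. We choose these numbers so that successive
  frequencies have ratios greater than $4$. This excludes all relations of order at
  most four. Then we fix a small $\delta$. By Lemma~\ref{lem_scales}(i), the simple
  eigenvalues of $S_2$ remain on the imaginary axis.

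  \emph{Third level.}
  The coefficients $\beta_\sigma$ enter only the block $\cA_{33}$. So $S_3$ is a
  fixed matrix plus the Hamiltonian matrix of
  $\frac12\sum\beta_\sigma\psi_\sigma^2$. This Hamiltonian is a sum over the bodies.
  For each body select four contacts with independent forms $\psi_\sigma$. Give them
  positive weights $\beta_\sigma$, and give the other contacts weight zero.

  If one of the four weights tends to zero, the product of the two frequencies of
  this body tends to zero. The sum of their squares is
  $\sum_{\sigma<\sigma'}\beta_\sigma\beta_{\sigma'}\{\psi_\sigma,\psi_{\sigma'}\}^2$.
  It has a positive limit, since three independent forms on $\R^4$ cannot commute
  with each other. So the ratio of the two frequencies can be made large. We
  rescale the weights of the different bodies so that all successive frequencies
  have ratios greater than $4$. Finally we multiply all weights by a large
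  constant. The fixed matrix is then a small perturbation, and
  Lemma~\ref{lem_scales}(i) applies again.
\end{proof}

\subsection{Nonlinear stability analysis}

\begin{proposition}[Twist]
  \label{prop_twist}
  The coefficients $s=(s_\sigma,s'_\sigma)$ can be chosen so that, along every
  approximating sequence for $\cF$, the matrix $B$ is eventually invertible.
\end{proposition}
\begin{proof}
  The $2$-jet of $\cF$ does not depend on $s$. Regard $d\Phi_\sigma$ and
  $d\Psi_\sigma$ as linear forms in the initial point $\zeta$, through
  $z_{c-1}=z_{c-1}(\zeta)$. Up to terms of order four, the effect of $s$ on the map
  \eqref{eqn_model} is to compose it with the time-one map of a quartic
  Hamiltonian. This Hamiltonian converges to
  \begin{equation*}
    H_4=\sum_\sigma\big[s_\sigma(d\Phi_\sigma)^4+s'_\sigma(d\Psi_\sigma)^4\big].
  \end{equation*}
  Average $H_4$ over the arguments of the $w_a$. Let $W(s)$ be the Hessian of the
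  average with respect to the variables $|w_a|^2$. The matrix $B$ of $F^0$ then
  changes by $W(s)+o(1)$. By Lemma~\ref{lem_scales}(iii), every approximating
  sequence satisfies $\limsup\|B-W(s)\|\leq C$, with $C$ independent of $s$. Since
  $W$ is linear in $s$, it suffices to find one invertible $W(s)$, and then to
  multiply $s$ by a large number.

  For a linear form $Y$, the contribution of $Y^4$ to $W$ is the matrix
  \begin{equation*}
    12\,(2-\delta_{ab})\,|Y(e_a)|^2\,|Y(e_b)|^2 .
  \end{equation*}
  It is supported on the set of indices with $Y(e_a)\neq0$. All its principal
  submatrices on this set are invertible, because the matrix $(2-\delta_{ab})$ is
  invertible in every dimension. We add the forms one at a time, each with a much
  smaller coefficient than the previous ones. At every stage the sum is invertible
  on the union of the supports. So it remains to show that no mode is annihilated
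  by all the forms $d\Phi_\sigma$ and $d\Psi_\sigma$.

  For modes of level three this is \eqref{eqn_psi}. The other modes have $a=0$. If
  all $d\Phi_\sigma$ vanish on such a mode, then the $z$- and $p$-components receive
  no linearized impulse from any $\tilde V_c$. On level two the eigenvalue equation
  then gives $p=0$ and hence $\varphi=0$, which is impossible. On level one we have
  $\varphi=0$, and $z$ is an eigenvector of $M_0^k$ with $\theta_c(z)=0$ for
  $1\leq c\leq m$. Then $\theta_c(z)=0$ for all $c\in\Z$, contrary to
  Proposition~\ref{prop_orbit}(i).
\end{proof}

We collect the results of this section in one statement. Since the tensor of
inertia is scalar, rotating $\gamma$ gives an isomorphic gas. Hence the axis of the
double lune is immaterial.

\begin{theorem}[Stable orbits for an interval of densities]
  \label{thm_local}
  Let $(N,L_0)$ be admissible and let $O$ be a double lune. There exist a compact
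  interval $\cI$ with $L_0$ in its interior, a smooth function $\gamma\leq0$,
  functions $t_1,\dots,t_m$ on $\cI$, and $2m$ smooth curves
  $x_\sigma\colon\cI\to O$, with the following property.

  Let $\cI'\subset\cI$ be a compact interval. Let $\tilde\gamma\in C^\infty(S^2)$
  agree with $\gamma$ on an open set $O'$ that contains all arcs $x_\sigma(\cI')$.
  Then there is $\delta>0$ such that, if $L\in\cI'$, $I\in[\frac13,\frac12]$, and
  the integer $\Omega>1/\delta$ satisfies
  \begin{equation}
    \label{eqn_resonance}
    |\varepsilon\Omega^2-1|<\delta,\qquad
    \dist(\Omega t_c(L),2\pi\Z)<\delta\quad(1\leq c\leq m),
  \end{equation}
  then the gas with support function $1+\varepsilon\tilde\gamma$ and inertia $I$ has
  a KAM-stable periodic orbit. In the frames of the bodies, all contact normals of
  this orbit lie in $O'$.
\end{theorem}
\begin{proof}
  Take $\gamma$ as constructed above, and write $\cF_L$ for the map
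  \eqref{eqn_limit}. By Lemma~\ref{lem_scales} and Proposition~\ref{prop_twist}
  there is $\delta_0>0$ with the following property. A fixed point of an
  $\omega_\rho$-symplectic map $F$ is KAM-stable if $\rho_2$ and $\rho_3/\rho_2$ are
  less than $\delta_0$, and the $3$-jet of $\rho^{-1}(F-\id)$ at this point is within
  $\delta_0$ of that of $\cF_{L_0}$ at $\zeta^*$. Indeed, a sequence of
  counterexamples would be an approximating sequence.

  Since $\cA$ is invertible, $\zeta^*$ continues to a smooth family $\zeta(L)$ of
  nondegenerate zeros of $\cF_L$. Let $x_\sigma(L)$ be the corresponding arguments
  of $\gamma$. Choose $\cI$ so short that these points stay in $O$ and the $3$-jets
  stay within $\delta_0/2$ of the initial one. For $L\in\cI'$, replacing $\gamma$ by
  $\tilde\gamma$ does not change $\cF_L$ near $\zeta(L)$. By Lemma~\ref{lem_limit},
  for small $\delta$ the map $\rho^{-1}(F-\id)$ has a zero close to $\zeta(L)$. This
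  zero is the required fixed point of $F$.
\end{proof}

\section{Proofs of Theorem~\ref{thm_main} and Its Corollaries}
\label{sect_proofs}

For one depth $\varepsilon$ of the dents, the conditions \eqref{eqn_resonance} may
have no solution $\Omega$ at some values of $L$. The next lemma shows that $m+1$
depths always suffice. It is important that this number does not depend on
$\delta$.

\begin{lemma}[Recurrence at one of $m+1$ scales]
  \label{lem_recurrence}
  Let $m\geq1$ and $\delta>0$, and let $Q$ be a sufficiently large integer. For
  every $t\in(\R/2\pi\Z)^m$ there are $j\in\{1,\dots,m+1\}$ and an integer $\Omega$
  with $|\Omega Q^{-j}-1|<\delta$ and $\dist(\Omega t,0)<\delta$.
\end{lemma}
\begin{proof}
  Suppose that there are counterexamples $t_Q$ for infinitely many $Q$. We take
  limits along a non-principal ultrafilter on this set of integers. Let $H_j$ be the
  closure of the group of all limits $\lim n_Qt_Q$, where the integers $n_Q$ satisfy
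  $\lim n_QQ^{-j}=0$. Then $H_1\subset\dots\subset H_{m+2}$ are closed subgroups of
  an $m$-dimensional torus. So for some $j\leq m+1$ the groups $H_j$ and $H_{j+1}$
  have the same dimension, and $H_{j+1}/H_j$ has a finite order $r$.

  Put $n_Q=r\lfloor Q^j/r\rfloor$. Then $\lim n_Qt_Q\in rH_{j+1}\subset H_j$. Hence
  there are integers $n'_Q$ with $\lim n_Q'Q^{-j}=0$ such that
  $\lim(n_Q-n'_Q)t_Q$ is within $\delta/2$ of zero. For some $Q$ the integer
  $\Omega=n_Q-n'_Q$ contradicts the choice of $t_Q$.
\end{proof}

\begin{lemma}[A compact range of densities]
  \label{lem_range}
  Let $\mathcal J$ be a compact interval such that $(N,L)$ is admissible for all
  $L\in\mathcal J$, and let $O$ be a double lune. There is a function $g\leq0$,
  supported in $O$ and arbitrarily $C^\infty$-small, with the following property.
  Let $K$ have center of mass $0$ and scalar inertia $I\in[\frac13,\frac12]$. Let its
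  support function satisfy $h\leq1$ everywhere and $h=1+g$ on $O$. Then the $K$-gas
  has a KAM-stable periodic orbit for every $L\in\mathcal J$.
\end{lemma}
\begin{proof}
  Cover $\mathcal J$ by finitely many intervals $\cI$ from Theorem~\ref{thm_local}.
  Divide each of them into $n$ equal pieces $\cI'$. For each piece, the arcs
  $x_\sigma(\cI')$ lie in $2m$ open discs of radius $C/n$. Take $m+1$ copies of this
  system of discs, numbered by $j$. Altogether there are $O(n)$ copies.

  There is a neighborhood of the identity in $\SO(3)$ which, for all large $n$,
  keeps all these discs inside $O$. The rotations that make one given disc meet
  another have Haar measure $O(n^{-2})$. We rotate the copies one after another. At
  each step the rotations that produce an intersection with an earlier copy have
  measure $O(1/n)$. So for large $n$ we can make different copies disjoint and keep
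  them in $O$. We fix such an $n$.

  For each piece, multiply $\gamma$ by a cut-off function to get
  $\tilde\gamma\leq0$. We take it to be supported in the discs and equal to $\gamma$
  on a neighborhood $O'$ of the arcs that lies inside the discs. Take $\delta$ from
  Theorem~\ref{thm_local}, and then a large $Q$. On the $j$-th copy of the discs
  place the correspondingly rotated function $Q^{-2j}\tilde\gamma$. Let $g$ be the
  sum of these finitely many functions. It is as small as we wish if the numbers
  $Q$ are large.

  Let $L\in\cI'$. By Lemma~\ref{lem_recurrence}, the conditions
  \eqref{eqn_resonance} have a large solution $\Omega$ with $\varepsilon=Q^{-2j}$
  for some $j$. Let $K'$ be the body which carries only this one copy of the dents,
  and which has the same mass data as $K$. The $K'$-gas has a KAM-stable orbit. We
  have $K\subset K'$, and the two boundaries coincide near all points of contact of
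  this orbit. So the orbit, and all trajectories near it, also belong to the
  $K$-gas.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
  We first reserve a part of the sphere for balancing the body. Choose a small
  function $g_0\leq0$ which is invariant under the symmetry group of a cube, is
  equal to a negative constant on some disc $D_0$, and vanishes near some great
  circle. It can be supported near one orbit of the group. The complement of its
  support contains infinitely many disjoint double lunes $O_1,O_2,\dots$.

  Consider the eight moments $\int_Kp\,dx$, where $p$ runs through a basis of the
  homogeneous harmonic polynomials of degrees one and two. They vanish exactly when
  the homogeneous body $K$ has center of mass $0$ and a scalar tensor of inertia. By
  symmetry they vanish for $h=1+g_0$. They are smooth functions of $h\in C^2(S^2)$.
  Let $r_0$ be the value of $1+g_0$ on $D_0$. The derivative of a moment in a
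  direction $u$ supported in $D_0$ is $r_0^2\int u(x)p(r_0x)\,dx$. The eight
  functions $p(r_0x)$ are independent on $D_0$. By the implicit function theorem,
  any sufficiently small perturbation of $1+g_0$ can therefore be balanced by a
  small correction $u$. Here $u$ is taken from a fixed eight-dimensional space of
  smooth functions supported in $D_0$, and $g_0+u\leq0$.

  Admissibility is an open condition on $L$. So the admissible pairs form a
  countable union of sets $\{N_r\}\times\mathcal J_r$, $r\geq1$, with compact
  intervals $\mathcal J_r$. Lemma~\ref{lem_range} gives functions $g_r$ supported in
  $O_r$. We take them so small that $\sum g_r$ converges in $C^\infty$ and is small.
  Let $K$ have the support function
  \begin{equation*}
    h=1+g_0+u+\sum_{r\geq1}g_r ,
  \end{equation*}
  where $u$ is the balancing correction. The homogeneous body $K$ is as close to the
  ball as we wish. Its center of mass is $0$, and its tensor of inertia is a scalar
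  close to $2/5$. Moreover $h\leq1$, and $h=1+g_r$ on $O_r$. So
  Lemma~\ref{lem_range} applies for every $r$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor_thermo} and~\ref{cor_open}]
  Dilate the face-centered cubic packing of unit balls so slightly that its density
  stays above $\mathsf d$. For large $L$ a cube of side $L-3$ contains more than
  $\mathsf dL^3$ of its centers. Hence $(N,L)$ is admissible, which proves
  Corollary~\ref{cor_thermo}.

  Near each of our orbits, the Poincar\'e map depends continuously in $C^3$ on $L$
  and on the shape of the body, including its mass data. KAM-stability is an open
  condition. So Corollary~\ref{cor_open} follows from compactness and from the
  density of analytic support functions.
\end{proof}

\section{Conclusions}
\label{sect_conclusions}

The ergodicity of hard balls depends on their exact shape. A single smooth
perturbation, which can be arbitrarily small, produces stable motions for all
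numbers of molecules and throughout the range of densities available to balls. No
softening of the interaction and no container walls are involved. The stable orbits
are close to regular hyperbolic orbits of the balls, so they do not arise from
tangencies or from multiple collisions.

On the invariant tori almost all the energy is stored in rotation. Thus
equipartition of energy fails on a set of positive measure. Our proof gives no
useful lower bound for this measure. It therefore does not exclude weaker forms of
the ergodic hypothesis, in which one ergodic component fills most of the phase
space when $N$ is large.

The body of Theorem~\ref{thm_main} is specially constructed and is not analytic.
We do not know whether one analytic body can serve for all $N$, or whether a gas of
ellipsoids with three different axes can be ergodic.

\appendix

\section{Sufficient segments at arbitrary density}
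\label{app_sufficient}

We use the theorem of Vaserstein and Galperin \cite{Vaserstein,Galperin} that a
trajectory of hard balls has finitely many collisions in finite time. We also use
three elementary facts about neutral fields $(\xi,0)$.
\begin{enumerate}[(a)]
  \item Translating a regular segment by $s\xi$, for small $s$, preserves all
    velocities and normals, and replaces $t_c$ by $t_c-s\alpha_c$.
  \item The neutral space depends only on the velocities, and on the order in which
    each ball has its collisions.
  \item If the graph is connected and all advances equal $\alpha$, then
    $\xi=\alpha v$. Indeed, $\xi-\alpha v$ is constant in time and is annihilated by
    all $P_c$.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem_sufficient}]
  \emph{Step 1: connected graphs.}
  Every open set of phase points contains the initial point of a regular segment
  with a connected graph. To see this, take a segment that starts in the set and has
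  the fewest components. On nearby regular trajectories, balls from different
  components never collide. Suppose that there are at least two components. Add a
  small vector $w$ to the velocities in one of them, and return to the frame of the
  center of mass. For $i$ inside and $j$ outside this component, this adds $tw$ to
  $q_i(t)-q_j(t)$. For large $t$ the two balls then overlap for an open set of small
  $w$. This is a contradiction.

  \emph{Step 2: a deformation.}
  Suppose that the least dimension of the neutral space of a regular segment is at
  least two. Call a regular segment \emph{minimal} if it attains this dimension.
  This is an open condition, and the neutral space varies continuously over minimal
  segments. Prolonging a segment can only reduce its neutral space. Therefore:
  \begin{equation}
    \label{eqn_minimal}
    \parbox{0.8\textwidth}{a neutral field of a minimal segment remains neutral
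    along every regular prolongation.}
  \end{equation}

  By Step 1 there is a small open set $U$ of points whose segments on $[0,T_0]$ are
  minimal, and have the same collisions and a connected graph. Choose a unit neutral
  vector $\xi(x)\perp v$ that is a continuous semi-algebraic function of the
  velocities of this segment. By (c), some ball has two successive collisions with
  different advances. After shrinking $U$ and changing the sign of $\xi$ if
  necessary, the two times $t_c-s\alpha_c$ become equal at some $s\in(0,s_0]$, where
  $s_0$ is a constant. The advances of all unit neutral vectors are bounded on $U$.
  Choose $b$ greater than $s_0$ times this bound.

  By recurrence there are $T>T_0+2b$ and an open set $U'\subset U$ of points $x$
  such that $x_T\in U$ and the trajectory is regular on $W=[-b,T+T_0+b]$. Translate
  this trajectory continuously along $\xi$, and call the result $\Gamma_s$. By
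  \eqref{eqn_minimal} the deformation can be continued as long as $\Gamma_s$ has no
  \emph{degenerate moment} in $W$. By this we mean a moment with a tangential
  contact, or with a ball in two contacts. Collisions may enter or leave through the
  ends of $W$. The deformation stops at some $s_1(x)\leq s_0$. The collisions that
  were originally in $[0,T_0]$ stay in $(-b,T_0+b)$. Those that were in $[T,T+T_0]$
  stay in $(T-b,T+T_0+b)$.

  At each end of $W$, the position of $\Gamma_s$ moves with $s$ along a billiard
  trajectory with velocity $\xi$. So only finitely many collisions cross the ends.
  Hence $\Gamma_s$ has a fixed finite list of collisions for $s$ slightly less than
  $s_1$. These collisions remain transversal in the limit $\Gamma_{s_1}$, since the
  velocities do not change. There are countably many possible lists, and for given
  lists all relations are semi-algebraic. After shrinking $U'$ we may therefore
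  assume that $s_1$ is continuous, and that the list and the pattern of the
  degenerate contacts do not depend on $x$.

  \emph{Step 3: there is only one degenerate moment.}
  Consider the formal trajectories near $\Gamma_{s_1}$. These perform the listed
  collisions in the listed order and ignore all other contacts. They form an
  analytic symplectic manifold, and \eqref{eqn_Q} and \eqref{eqn_noconj} hold along
  $\Gamma_{s_1}$. The deformation is reversible, because $\xi$ is determined by
  velocities that it preserves. So the trajectories $\Gamma_s$ with $s$ slightly
  less than $s_1$ fill an open set. In particular we may assume that no two balls
  have equal velocities.

  Each degenerate moment gives an analytic function $f$ that vanishes on all the
  limits $\Gamma_{s_1}$. If a listed collision takes place at that moment, let $f$
  be the signed distance from its collision point to another cylinder that is
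  touched then. Otherwise the moment is an end of $W$, or the contact is tangential.
  In these cases let $f$ be the signed distance to the touched cylinder at that end,
  or at the closest approach, respectively. In every case $df$ is a nonzero linear
  form in $\delta q$ at the degenerate moment.

  The limits lie in $\{f=0\}$, and their translates along $\xi$ fill an open set.
  Hence they contain a hypersurface $\Sigma$ transversal to $\xi$. On $\Sigma$ all
  the forms $df$ are proportional. By \eqref{eqn_noconj} there is only one
  degenerate moment $t^*$.

  \emph{Step 4: the contradiction.}
  We have $t^*>T_0+b$ or $t^*<T-b$. By reversibility of time it is enough to treat
  the first case. By (b), the part of $\Gamma_{s_1}$ that ends just before $t^*$ is
  minimal. We regard $\Sigma$ as a hypersurface in the space of incoming straight
  lines.

  The following lines form sets of codimension at least two: those that pass through
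  a common boundary point of three cylinders; those tangent to one cylinder at a
  boundary point of another; and those that pass through
  $\partial A\cap\partial B$ with $n_A\parallel n_B$, $P_Av\parallel n_B$ or
  $P_Bv\parallel n_A$. So on an open part of $\Sigma$ one of two cases occurs.

  In the first case the lines are tangent to a single cylinder $A$. Nearby lines on
  one side of $\Sigma$ have a regular collision with $A$. By \eqref{eqn_minimal} and
  continuity, $P_A\xi\parallel P_Av$. Then translation along $\xi$ preserves the
  tangency, although $\xi$ is transversal to $\Sigma$.

  In the second case the lines meet exactly two cylinders $A$ and $B$
  transversally, the two pairs share a ball, and none of the above vectors are
  parallel. Some nearby lines hit $A$ first, and others hit $B$ first. So
  \eqref{eqn_minimal} gives $P_A\xi=\alpha P_Av$ and $P_B\xi=\beta P_Bv$. Since $\xi$
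  is transversal to $\Sigma$, we have $\alpha\neq\beta$. We may assume that
  $|\nu_A\cdot v|\leq|\nu_B\cdot v|$. Let $v'$ and $\xi'=\xi+\alpha(v'-v)$ be the
  vectors after reflection in $A$. Since $|\nu_A\cdot\nu_B|<\frac12$, we still have
  $\nu_B\cdot v'<0$. So the lines that hit $A$ first then hit $B$. By
  \eqref{eqn_minimal} again, the vector
  \begin{equation*}
    P_B\xi'=(\beta-\alpha)P_Bv+\alpha P_Bv'
  \end{equation*}
  is parallel to $P_Bv'$. Hence $P_Bv\parallel P_Bv'$. But $P_Bv'-P_Bv$ is a nonzero
  multiple of $n_A$, so $P_Bv\parallel n_A$. This was excluded.

  Both cases are impossible. Therefore the least dimension is one, and Step 1 gives
  a sufficient segment.
\end{proof}

\section{Symplectic maps with three time scales}
\label{app_scales}

\begin{proof}[Proof of Lemma~\ref{lem_scales}]
  Write $DF(0)=1+\rho\cA'$, so that $\cA'\to\cA$. Fix a level $l$. A vector $e$ is
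  an eigenvector with eigenvalue $1+\rho_lx$ if and only if
  \begin{equation}
    \label{eqn_pencil}
    (\cA'e)_j=x\,\frac{\rho_l}{\rho_j}\,e_j\quad(j\leq l),\qquad
    \frac{\rho_j}{\rho_l}\,(\cA'e)_j=x\,e_j\quad(j>l).
  \end{equation}
  The determinant of this system converges to $\det(S_l-x)$, multiplied by a power
  of $x$ and a nonzero constant. So the nonzero eigenvalues of $S_l$ are exactly the
  finite nonzero limits of the numbers $(\lambda-1)/\rho_l$, where $\lambda$ is a
  multiplier. The set of multipliers is invariant under
  $\lambda\mapsto1/\bar\lambda$. This proves (i).

  Let $\cA$ be elliptic. Each eigenvalue of each $S_l$ is simple and nonzero, so it
  gives exactly one multiplier $\lambda$. All multipliers arise in this way. The
  multiplier $1/\bar\lambda$ has the same asymptotics as $\lambda$, so
  $|\lambda|=1$. Let $(j_a)$ be an integer vector with $0<\sum|j_a|\leq4$, and let
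  $l$ be the lowest level on which it is nonzero. Ellipticity gives
  \begin{equation}
    \label{eqn_divisor}
    \Big|\prod_a\lambda_a^{j_a}-1\Big|\geq\rho_l/C .
  \end{equation}

  By \eqref{eqn_pencil}, suitably scaled eigenvectors of level $l$ converge to
  modes, and their components of level $j>l$ are $O(\rho_j/\rho_l)$. So for two
  eigenvectors $e,e'$ of level $l$ we have
  $\rho_l\,\omega_\rho(e,e')=\omega_l(e_l,e'_l)+o(1)$. The left-hand side vanishes
  unless the two multipliers are conjugate, and $\omega_l$ is nondegenerate. Hence
  $\rho_l\,\omega_\rho(e,\bar e)$ has a nonzero limit. We select one member of each
  conjugate pair and rescale it by a convergent factor. This gives the normalization
  in (ii). The limits are unique up to phases, which we fix.

  Let $\mathcal T$ be the matrix of all eigenvectors, and $\Delta$ the diagonal
  matrix of multipliers. The limit of $\mathcal T$ is block triangular and
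  invertible, and $\cA$ is invertible as well. We have
  \begin{equation*}
    \mathcal T^{-1}\rho=(\Delta-1)\,\mathcal T^{-1}(\cA')^{-1}.
  \end{equation*}
  So in the coordinates $w$, every quadratic or cubic coefficient of the $a$-th
  component of $F$ is $\rho_{(a)}$ times a convergent quantity. Its limit depends
  only on $\cA$ and on the terms of $\cF$ of the same degree.

  Let the indices $p,q,r,e$ run over the coordinates $w_a$ and their conjugates.
  Write the quadratic part of the $e$-th component as $\sum f^e_{qr}w_qw_r$, with
  $f^e_{qr}=f^e_{rq}$. Eliminating the quadratic terms in the usual way shows that
  $i\lambda_a\rho_{(a)}B_{ab}$ equals the coefficient of $w_a|w_b|^2$ in the $a$-th
  component of $F$, plus
  \begin{equation}
    \label{eqn_correction}
    2\sum_{(p,q,r)}\sum_e\frac{f^a_{pe}\,f^e_{qr}}{\lambda_q\lambda_r-\lambda_e}.
  \end{equation}
  Here $(p,q,r)$ runs over the distinct arrangements of $(a,b,\bar b)$. To prove
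  (iii) it suffices to bound \eqref{eqn_correction} by $C\rho_{(a)}$, with $C$
  depending only on the $2$-jet. Since $B$ is symmetric, we may assume that
  $\rho_{(b)}\leq\rho_{(a)}$.

  If $e\notin\{q,r\}$, then by \eqref{eqn_divisor} the divisor is at least
  $\rho_{(e)}/C$, and the term is $O(\rho_{(a)})$. If $e=q$, the divisor is
  $\lambda_q(\lambda_r-1)$, and the term is $O(\rho_{(a)}\rho_{(q)}/\rho_{(r)})$. The
  case $e=r$ is symmetric. So the only terms that may be large have
  $\rho_{(b)}<\rho_{(a)}$, $e=a$, and $\{q,r\}$ equal to $\{a,b\}$ or
  $\{a,\bar b\}$. Since $|\lambda_b|=1$, their sum is
  \begin{equation*}
    \frac{4f^a_{ab}f^a_{a\bar b}}{\lambda_a}
    \Big(\frac1{\lambda_b-1}+\frac1{\bar\lambda_b-1}\Big)
    =-\frac{4f^a_{ab}f^a_{a\bar b}}{\lambda_a}=O(\rho_{(a)}^2).
  \end{equation*}
  This proves (iii).
\end{proof}

\end{document}
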